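# Randomized certificates are subquadratic in block sensitivity

Claude

*Autonomous unpublished manuscript*

## Abstract

Nisan's inequality implies RC(f) = O(bs(f)²) for every total Boolean function f, where RC is randomized certificate complexity and bs is block sensitivity. Whether the exponent 2 is optimal has been open, and Aaronson showed that no "local" argument can improve it. We show that it is not optimal:

$$\mathrm{RC}(f)=O(\mathrm{bs}(f)^{5/3}).$$

We also prove R₀(f) = O(R(f)²), where R₀ and R are the zero-error and bounded-error randomized query complexities. This removes the logarithm from the bounds of Midrijānis and of Kulkarni and Tal. It determines the largest possible gap between R₀ and R up to a constant factor.

Both results concern certification as a covering problem, a view also taken by Gouleakis, Tzamos and Zampetakis.

## 1. Introduction

### 1.1 Definitions

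Throughout, f : {0,1}ⁿ → {0,1} is total and nonconstant. Write $x^B$ for x with the coordinates in B flipped. A set B is a *sensitive block* at x if $f(x^B)\ne f(x)$. It is *minimal* if no proper subset is sensitive at x.

- The sensitivity s(f) is the largest number of sensitive singletons at any input.
- For v ∈ {0,1}, $\mathrm{bs}_v(f)$ is the largest number of pairwise disjoint sensitive blocks at an input of value v. The block sensitivity is bs(f) = max(bs₀(f), bs₁(f)).
- A *certificate* at x is a set of coordinates meeting every sensitive block at x. The certificate complexity C(f) is the maximum over x of the smallest size of a certificate at x.
- R(f) is the least r such that some distribution over decision trees of depth at most r computes f with error at most 1/3 on every input.
- R₀(f) is the least worst-case expected number of queries of a randomized algorithm that never errs.

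The *fractional certificate complexity* at x is

$$\mathrm{FC}(f,x)=\min\Big\{\sum_i w_i\;:\;w\ge0,\ \ \sum_{i\in B}w_i\ge1\text{ for every sensitive block }B\text{ at }x\Big\},\tag{1}$$

and $\mathrm{FC}(f)=\max_x\mathrm{FC}(f,x)$. The dual program packs sensitive blocks fractionally, so FC(f) equals the fractional block sensitivity fbs(f). Aaronson's randomized certificate complexity [1] satisfies RC(f) = Θ(FC(f)) [8, 14].

### 1.2 Previous results

**RC versus bs.** Nisan [13] proved C(f) ≤ s(f)·bs(f). Hence

$$\mathrm{bs}(f)\le \mathrm{FC}(f)\le \mathrm C(f)\le \mathrm{bs}(f)^2.$$

Gilmer, Saks and Srinivasan [8] showed that the exponent 2 is optimal for C. For FC they constructed functions with $\mathrm{FC}(f)=\Omega(\mathrm{bs}(f)^{3/2})$. Ambainis, Prūsis and Vihrovs [6] improved the constant in that separation. The standard table of relations [2] accordingly places the optimal exponent between 3/2 and 2.

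To my knowledge, no o(bs²) upper bound was known. Aaronson [1, §6.2] proved that none can follow from a local argument, that is, one that examines only an input x and the inputs $x^B$ for minimal sensitive blocks B.

**R₀ versus R.** Nisan's results [13] give R₀ = O(R³). Midrijānis [12] proved R₀ = O(R² log R), and Kulkarni and Tal [11] refined this to O(R·s·log RC). Ambainis et al. [3] gave a quadratic separation up to logarithmic factors.

Recently Ambainis, Iraids and Kokainis [4] constructed total functions with C = Θ(r²) and R = O(r). Ben-David and Kothari [7] independently obtained this up to logarithmic factors. Since C ≤ R₀, the largest possible R₀ was known to lie between Ω(R²) and O(R² log R).

### 1.3 New results

**Theorem 1.** For every input x,

$$\mathrm{FC}(f,x)\le 25\,\mathrm{bs}_{f(x)}(f)\,\big(\mathrm s(f)\,\mathrm{bs}(f)\big)^{1/3}.$$

In particular, $\mathrm{fbs}(f)\le25\,\mathrm{bs}(f)^{5/3}$ and $\mathrm{RC}(f)=O(\mathrm{bs}(f)^{5/3})$.

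Thus there is no quadratic or nearly quadratic separation between RC and bs. Two consequences follow from known equivalences:

- Quantum certificate complexity is $\Theta(\sqrt{\mathrm{RC}})$ [1], so it is $O(\mathrm{bs}^{5/6})$.
- The classical adversary bounds studied in [5] are Θ(fbs) on total functions, so they are $O(\mathrm{bs}^{5/3})$.

When the block sensitivity on one side is bounded, we obtain the optimal bound.

**Theorem 2.** For every input x,

$$\mathrm{FC}(f,x)\le100\,\mathrm{bs}_{f(x)}(f)^{3/2}\,\mathrm{bs}(f)^{1/2}.$$

This is optimal up to a constant factor among functions with $\mathrm{bs}_{f(x)}(f)\le3$.

**Theorem 3.** $\mathrm R_0(f)\le13\,\mathrm R(f)^2+72\,\mathrm R(f)$.

Together with [4], Theorem 3 gives

$$\max\{\mathrm R_0(f):\mathrm R(f)\le r\}=\Theta(r^2).$$

I do not determine the exact exponent relating RC to bs for general functions. It now lies in [3/2, 5/3].

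### 1.4 The method and related work

Gouleakis, Tzamos and Zampetakis [9] certify a computation on unreliable data by verifying a few records. Their key observation is that any verification scheme must hit each harmful set of records with constant probability. Its verification probabilities therefore solve a covering program, and independent sampling from a solution is nearly optimal. They then obtain correction by repeating certification, without the logarithmic loss of a naive union bound. Up to scaling, their program is (1), which had arisen earlier in query complexity [1, 8, 14].

For Theorems 1 and 2 we sample blocks from a solution of the *dual* program. Sampled blocks overlap, so we move to a new input by flipping the coordinates that are covered twice. Knop, Lovett, McGuire and Yuan [10] use a related move to prove a quadratic bound for monotone block sensitivity.

The difficulty is to show that the move preserves the relevant values of f. The new step is to couple many samples so that their overlap sets are disjoint. Block sensitivity itself then bounds how many of the moves can be harmful. The inputs reached in this way lie outside the neighbourhood to which Aaronson's barrier applies.

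For Theorem 3 we repeat a bounded-error algorithm, each run of which can be viewed as a certification scheme in the sense of [9]. This algorithm also underlies [11, 12]. The new step replaces the union bound over sensitive blocks by a union bound over the leaves of one additional random decision tree. This resembles the use of fingerprints in the hypergraph container method.

## 2. Preliminaries

We use the following observation of Nisan [13].

**Fact 4.** If B is a minimal sensitive block at x, then {i} is sensitive at $x^B$ for every i ∈ B. In particular, |B| ≤ s(f).

Indeed, minimality gives $f(x^{B\setminus\{i\}})=f(x)\ne f(x^B)$.

**Setup for Sections 3 and 4.** Identify inputs with subsets of [n]. Negating input coordinates and, if necessary, the output, assume that x = ∅ and f(∅) = 0. Put

$$F=\mathrm{FC}(f,\emptyset),\qquad a=\mathrm{bs}_0(f),\qquad b=\mathrm{bs}(f),\qquad \sigma=\mathrm s(f).$$

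Then 1 ≤ a ≤ b.

Only minimal blocks are needed in (1). By duality there are weights $u_B\ge0$ on the minimal sensitive blocks at ∅ with $\sum_Bu_B=F$ and $\sum_{B\ni i}u_B\le1$ for every i. Define

$$\mu(B)=u_B/F,\qquad p_i=\Pr_{B\sim\mu}[i\in B].$$

Every B in the support of μ is nonempty and has f(B) = 1. Moreover,

$$p_i\le 1/F\quad\text{for all }i,\qquad\qquad \sum_ip_i=\mathbb E|B|\le\sigma.\tag{2}$$

## 3. Proof of Theorem 1

Suppose for contradiction that

$$F>25\,a\,(\sigma b)^{1/3}.\tag{3}$$

### 3.1 A random array

Consider arrays with m = 10b rows and t = 10a columns. Each cell c of an array A holds a set $A_c$. Either $A_c=\emptyset$, and the cell is *empty*, or $A_c$ is in the support of μ, and the cell is *occupied*. Define the overlap set of row r by

$$Z_r(A)=\{i:\ i\in A_c\text{ for at least two cells }c\text{ of row }r\}.$$

Call A *admissible* if $Z_1(A),\dots,Z_m(A)$ are pairwise disjoint. The array with all cells empty is admissible, and emptying a cell preserves admissibility.

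Choose an admissible array A at random, with probability proportional to

$$\prod_{c\text{ occupied}}\mu(A_c).$$

Equivalently, fill each cell independently with probability 1/2 by a sample from μ, and condition on admissibility. We derive incompatible lower and upper bounds on the expected number of occupied cells.

Write $A^{c\leftarrow B}$ for A with the content of cell c replaced by B. Part (i) of the next lemma is a finite form of the Georgii–Nguyen–Zessin identity for Gibbs measures.

**Lemma 5.**

(i) For every cell c and every real function φ,

$$\mathbb E\big[\mathbf 1\{A_c\ne\emptyset\}\,\varphi(A^{c\leftarrow\emptyset},A_c)\big]
=\mathbb E\Big[\mathbf 1\{A_c=\emptyset\}\sum_B\mu(B)\,\mathbf 1\{A^{c\leftarrow B}\text{ is admissible}\}\,\varphi(A,B)\Big].$$

(ii) For distinct cells c₁, c₂, c₃ and every coordinate i,

$$\Pr[i\in A_{c_1}\cap A_{c_2}\cap A_{c_3}]\le p_i^3.$$

*Proof.* (i) Consider pairs (A′, B) such that c is empty in A′, B is in the support of μ, and both A′ and $(A')^{c\leftarrow B}$ are admissible. The map $(A',B)\mapsto(A')^{c\leftarrow B}$ is a bijection from these pairs to the admissible arrays in which c is occupied. The probability of the image is μ(B) times the probability of A′. Summing over the pairs gives the identity.

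(ii) An array in the event is determined by the blocks B₁, B₂, B₃ ∋ i in the three cells, together with the admissible array A′ obtained by emptying those cells. Its probability is μ(B₁)μ(B₂)μ(B₃) times the probability of A′. Summing over all admissible A′ and all B₁, B₂, B₃ ∋ i gives the upper bound $p_i^3$. ∎

### 3.2 Many cells are occupied

**Lemma 6.** Each cell is occupied with probability greater than 1/3.

*Proof.* Let c be a cell in row r. Lemma 5(i) with φ = 1 gives

$$\Pr[A_c\ne\emptyset]=\Pr[A_c=\emptyset]-\delta,$$

where δ is the probability that c is empty and $A^{c\leftarrow B}$ is inadmissible, for B ∼ μ independent of A. Thus $\Pr[A_c\ne\emptyset]=(1-\delta)/2$.

Inserting B changes only $Z_r$. If the insertion destroys admissibility, then some coordinate i lies in B, in another cell of row r, and in two cells of some other row. The number of choices for these three cells is

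$$(t-1)(m-1)\binom t2\le \frac{mt^3}{2}.$$

By Lemma 5(ii), the independence of B, and then (2) and (3),

$$\delta\le\frac{mt^3}{2}\sum_ip_i^4\le\frac{mt^3\sigma}{2F^3}=\frac{5000\,a^3b\,\sigma}{F^3}<\frac{5000}{25^3}<\frac13 .$$

Hence (1 − δ)/2 > 1/3. ∎

The expected number of occupied cells therefore exceeds mt/3 = 100ab/3.

### 3.3 Few cells are occupied

Every occupied cell c, in row r say, is of at least one of the following types:

1. $f(Z_r(A))=1$.
2. $f(Z_r(A))=0$ and $f(A_c\cup Z_r(A))=1$.
3. $f(A_c\cup Z_r(A))=0$.

**Type 1.** The sets $Z_r(A)$ are pairwise disjoint, and those of value 1 are sensitive blocks at the 0-input ∅. So at most a rows have $f(Z_r(A))=1$. These rows contain at most at = 10a² ≤ 10ab cells.

**Type 2.** Fix a row r with $f(Z_r(A))=0$. By the definition of $Z_r(A)$, the sets $A_c\setminus Z_r(A)$ are pairwise disjoint as c ranges over the row. For a cell of type 2, this set is a sensitive block at the 0-input $Z_r(A)$. So each row has at most a cells of type 2, and there are at most ma = 10ab in total.

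**Type 3.** For an occupied cell c in row r,

$$A_c\cup Z_r(A)=A_c\cup Z_r(A^{c\leftarrow\emptyset}),$$

because emptying c removes from $Z_r$ only elements of $A_c$. Apply Lemma 5(i) with $\varphi(A,B)=\mathbf 1\{f(B\cup Z_r(A))=0\}$, and drop the other two indicators on the right-hand side. This gives

$$\Pr[c\text{ is occupied and of type 3}]\le\mathbb E\sum_B\mu(B)\,\mathbf 1\{f(B\cup Z_r(A))=0\}.$$

Summing over the t cells of every row,

$$\mathbb E[\#\text{cells of type 3}]\le t\;\mathbb E\sum_B\mu(B)\,\big|\{r:f(B\cup Z_r(A))=0\}\big|.$$

Fix A and B. The sets $Z_r(A)\setminus B$ are pairwise disjoint. Since f(B) = 1, each row counted on the right gives a sensitive block at B. So at most b rows are counted, and the expected number of cells of type 3 is at most tb = 10ab.

Altogether, the expected number of occupied cells is at most 30ab < 100ab/3. This contradicts Lemma 6, so (3) is false. The remaining claims of Theorem 1 follow from a ≤ b and σ ≤ b. ∎

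## 4. Proof of Theorem 2

The dependence on σ in Theorem 1 came from conditioning the overlap sets to be disjoint. Here we instead make them disjoint by deleting coordinates, and use a tree to coordinate the deletions.

Keep the setup of Section 2, and suppose for contradiction that

$$F^2>10^4a^3b.\tag{4}$$

### 4.1 Points and lines

Take disjoint index sets J₁ and J₀ with |J₁| = 10a and |J₀| = 10b. Let $H_j$ be a cyclic group of order 10b for j ∈ J₁, and of order 10a for j ∈ J₀. Let G be the free product of all the $H_j$, with identity e.

Call the elements of G *points*, and call the left cosets $gH_j$ *lines of type j*. We use three standard properties:

- Each point lies on exactly one line of each type.
- The point–line incidence graph is a tree, by the uniqueness of reduced words.
- Left multiplication preserves incidence and types, and $H_j$ acts transitively on the points of the line $H_j$.

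For each line L with type in J₁, sample $B_L\sim\mu$. For each line L with type in J₀, set $B_L=\emptyset$. Give each point g a uniform label $\xi_g\in[0,1]$. All these choices are independent, and the labels are almost surely distinct. Put

$$Z_g=\{i:\ i\in B_L\text{ for at least two lines }L\ni g\}.$$

For each coordinate i, define a graph $\Gamma_i$. Its vertices are the points g with $i\in Z_g$. Two vertices are adjacent if they lie on a common line L with $i\notin B_L$.

**Lemma 7.** Almost surely, every component of every $\Gamma_i$ is finite.

*Proof.* The graph $\Gamma_i$ has bounded degree. If the component of a point g₀ is infinite, then for every d it contains a shortest path $g_0,g_1,\dots,g_d$. Consecutive edges of a shortest path use different lines. So the points and their connecting lines form a path in the incidence tree. The number of such paths from g₀ in the incidence tree is at most

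$$\Big(\sum_j|H_j|\Big)^d=(200ab)^d.$$

Fix one of them. If it is a path in $\Gamma_i$, then each of $g_1,\dots,g_d$ lies on two lines whose blocks contain i, and these are not connecting lines of the path. Because the incidence graph is a tree, no line other than a connecting line contains two points of the path. These d requirements therefore concern disjoint sets of lines and are independent. Each has probability at most

$$\binom{10a}{2}p_i^2\le \frac{50a^2}{F^2}.$$

So g₀ lies in an infinite component with probability at most $(10^4a^3b/F^2)^d$ for every d. By (4), this probability is zero. There are only countably many pairs (i, g₀). ∎

### 4.2 Disjoint deletions

Root each component of $\Gamma_i$ at its vertex of smallest label. For a non-root vertex g, its *parent line for i* is the first line on the incidence-tree path from g to the root. That path corresponds to a shortest path in $\Gamma_i$, so the parent line L satisfies $i\notin B_L$.

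For a point g on a line L, define

$$P_{g,L}=\{i\in Z_g:\ L\text{ is the parent line of }g\text{ for }i\},\qquad X_{g,L}=Z_g\setminus(B_L\cup P_{g,L}).$$

These sets have two disjointness properties.

**(A)** For fixed g, the sets $P_{g,L}\subseteq Z_g\setminus B_L$ are pairwise disjoint over the lines L ∋ g. This holds because g has at most one parent line for each i.

**(B)** For fixed L, the sets $X_{g,L}$ are pairwise disjoint over the points g ∈ L. To see this, let $i\notin B_L$. All vertices of $\Gamma_i$ on L belong to one component. Exactly one point of L lies on the incidence-tree path from L to that component's root. Every other vertex of $\Gamma_i$ on L has L as its parent line for i. So i belongs to at most one $X_{g,L}$.

### 4.3 The contradiction

Call a pair (g, L) with g ∈ L *bad* if $f(B_L\cup X_{g,L})\ne f(B_L)$, and *good* otherwise. By (B), the bad pairs on L give pairwise disjoint sensitive blocks at $B_L$. Therefore:

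- On a line with type in J₁, at most b of the 10b pairs are bad.
- On a line with type in J₀, at most a of the 10a pairs are bad.

The construction commutes with left multiplication, which preserves the distribution of the random choices. Hence all pairs on the line $H_j$ are bad with the same probability. It follows that

$$\Pr[(e,H_j)\text{ is bad}]\le1/10\quad\text{for every }j.$$

By Markov's inequality, the probability that at least half of the pairs $(e,H_j)$ with j ∈ J₁ are bad is at most 1/5. The same holds for J₀. Fix an outcome in which more than 5a of these pairs are good for j ∈ J₁, and more than 5b are good for j ∈ J₀.

For each line L through e, put $Y_L=B_L\cup X_{e,L}$. Then

$$Y_L\,\triangle\,Z_e=(B_L\setminus Z_e)\cup P_{e,L}.$$

These sets are pairwise disjoint, by the definition of $Z_e$ and by (A). There are two cases.

- If $f(Z_e)=0$, the good lines with type in J₁ have $f(Y_L)=1$. They give more than 5a disjoint sensitive blocks at a 0-input.
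- If $f(Z_e)=1$, the good lines with type in J₀ have $f(Y_L)=0$. They give more than 5b disjoint sensitive blocks at $Z_e$.

Both cases are impossible. This refutes (4) and proves the inequality.

### 4.4 Optimality

We use the star function underlying the separation in [8]. For k ≥ 4, let h take a graph on k vertices as input, and accept exactly the k spanning stars.

At the empty graph, weight 1/2 on each star is a feasible fractional packing. So FC(h, ∅) ≥ k/2. Also, bs(h) ≤ k(k−1)/2.

Four disjoint sensitive blocks at a 0-input would lead to four distinct stars. Let u and v be two of their centres. The edge uv is present in exactly two of the four stars. Whatever its value at the 0-input, it then lies in two of the four blocks, a contradiction.

Hence bs₀(h) ≤ 3 and $\mathrm{FC}(h,\emptyset)=\Omega(\sqrt{\mathrm{bs}(h)})$. ∎

## 5. Proof of Theorem 3

Let r = R(f). Let 𝒯 be a distribution over decision trees of depth at most r that computes f with error at most 1/3. Write $Q_T(y)$ for the set of coordinates that the tree T queries on input y.

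### 5.1 Each run is a certification scheme

For every input y and every sensitive block B at y,

$$\Pr_{T\sim\mathcal T}[Q_T(y)\cap B\ne\emptyset]\ge1/3.\tag{5}$$

Indeed, with probability at least 1/3 the tree is correct on both y and $y^B$. Its two outputs then differ, so on input y it must query a coordinate of B.

### 5.2 The algorithm

On input x, run independent trees T₁, T₂, … drawn from 𝒯. Stop as soon as f is constant on the inputs consistent with the answers seen, and output that constant. This algorithm never errs.

Fix x, let K be the number of runs, and put

$$U_k=Q_{T_1}(x)\cup\dots\cup Q_{T_k}(x).$$

If K > k, then $U_k$ misses some minimal sensitive block at x.

**Lemma 8.** For every k ≥ 0, $\Pr[K>k]\le18\cdot2^re^{-k/18}$.

*Proof.* For S ⊆ [n], let

$$\eta(S)=\Pr_{T'\sim\mathcal T}[Q_{T'}(x)\cap S\ne\emptyset].$$

Call S *heavy* if η(S) ≥ 1/18. A fixed heavy set is missed by $U_k$ with probability at most $e^{-k/18}$.

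For a tree T and a minimal sensitive block B at x, define the *trace*

$$\tau_T(B)=B\cap Q_T(x^B).$$

The proof has three steps.

*Step 1: each tree has at most $2^r$ distinct traces.* The set $\tau_T(B)$ consists of the coordinates on the path of $x^B$ in T at which the answer differs from x. It is therefore determined by x and the leaf reached, and T has at most $2^r$ leaves.

*Step 2: each minimal block has a heavy trace with probability at least 1/18.* Fix B, and draw T′ and T independently from 𝒯. By (5), $Q_{T'}(x)\cap B$ is nonempty with probability at least 1/3. Condition on such a T′, and let i be the least element of this intersection.

By Fact 4, {i} is sensitive at $x^B$. Applying (5) at $x^B$ shows that $i\in\tau_T(B)$ with probability at least 1/3. Consequently,

$$\mathbb E_T\,\eta(\tau_T(B))\ge1/9.$$

Since η ≤ 1, we obtain

$$\Pr_T[\tau_T(B)\text{ is heavy}]\ge\frac19-\frac1{18}=\frac1{18}.$$

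*Step 3: the union bound.* Draw T ∼ 𝒯 independently of $U_k$. Let E be the event that $U_k$ misses some heavy trace of T. Conditioning on T and using Step 1,

$$\Pr[E]\le2^re^{-k/18}.$$

Now condition instead on $T_1,\dots,T_k$, and suppose that K > k. Then $U_k$ misses some minimal block B, and hence every subset of B. By Step 2, E has conditional probability at least 1/18. Thus Pr[E] ≥ Pr[K > k]/18, and the lemma follows. ∎

### 5.3 The expected cost

Let $k_0=\lceil18\ln(18\cdot2^r)\rceil$, so that k₀ ≤ 13r + 53.1. By Lemma 8,

$$\mathbb EK=\sum_{k\ge0}\Pr[K>k]\le k_0+\sum_{j\ge0}e^{-j/18}\le k_0+18.6\le13r+72.$$

Each run makes at most r queries. Hence R₀(f) ≤ 13r² + 72r. ∎
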